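\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\D}{\mathbb D}
\newcommand{\TT}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fU}{\mathfrak U}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\wh}{\widehat}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
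\newcommand{\sEnd}{\mathcal End}
\newcommand{\sExt}{\mathcal Ext}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}

\begin{document}

\title{Trivial Summands of Tilting Bundles on Symplectic Resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Combining quantization in positive characteristic with the real structure of a hyperk\"ahler cone, we prove that every conical symplectic resolution carries a tilting bundle having the structure sheaf as a direct summand. This property, a standing hypothesis in Losev's work on localization, was known for particular families of resolutions. We deduce that the underlying singularity has a noncommutative crepant resolution given by a Cohen--Macaulay module, and that its bounded derived category is a Verdier quotient of that of the resolution.
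\end{abstract}

\maketitle

\section{Introduction}

A theorem of Kaledin \cite{Ka1} provides every conical symplectic resolution $\pi:X\to Y$ with a tilting bundle, and so describes the derived category of $X$ by a noncommutative algebra. To compare that algebra with $Y$, or its deformations with the quantizations of $Y$, one wants $\cO_X$ to be a direct summand of the bundle. Kaledin's construction does not control the summands. The existence of a summand of rank one, which can then be twisted to $\cO_X$, was isolated by Losev as the hypothesis $(\heartsuit)$ of \cite[\S1.5]{Lo3}. It has been verified family by family: for cotangent bundles of partial flag varieties and their Slodowy slices \cite{BMR,BM}, for resolutions of symplectic quotient singularities \cite{BK1}, and for smooth Coulomb branches \cite{We}, which include hypertoric varieties and quiver varieties of finite and affine type $A$. There are also direct constructions when the fibers have dimension at most one \cite{VdB1} or, under an extra hypothesis, two \cite{TU}.

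In this paper we prove the property for all conical symplectic resolutions. We assume neither a group-theoretic description of $X$ nor a Hamiltonian torus action on it.

\subsection{Tilting Theorem}
A {\em conical symplectic resolution} is a projective birational morphism $\pi:X\to Y$ from a smooth complex symplectic variety to a normal affine variety, equivariant for an action of $\Gm$ that contracts $Y$ to a point and scales the symplectic form with positive weight. A {\em tilting bundle} is a vector bundle $E$ with $\Ext^{>0}(E,E)=0$ that generates the bounded coherent derived category as a thick subcategory.

\begin{thm}[Section \ref{main proof}]\label{main}
Every conical symplectic resolution $\pi:X\to Y$ carries a tilting bundle of the form $\cO_X\oplus E'$.
\end{thm}

\noindent
Thus $(\heartsuit)$ can always be arranged. Its consequences for quantizations of $X$ are worked out in \cite[\S1.5]{Lo3}. We record two consequences for the singularity $Y$ itself.

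\begin{corollary}[Section \ref{cor proofs}]\label{nccr}
There is a maximal Cohen--Macaulay $\C[Y]$-module $M$, having $\C[Y]$ as a direct summand, such that $\End(M)$ is a noncommutative crepant resolution of $Y$ in the sense of \cite{VdB2} and is derived equivalent to $X$.
\end{corollary}

\begin{corollary}[Section \ref{cor proofs}]\label{verdier}
The functor $R\pi_*$ induces an equivalence
\[
D^b(X)/\ker R\pi_*\simeq D^b(Y).
\]
\end{corollary}

\noindent
The second statement is the localization conjecture of Bondal and Orlov \cite{BO} for conical symplectic resolutions.

\subsection{Methods}
We obtain a tilting bundle $E$ in the manner of \cite{BMR,BK1,Ka1}, by splitting a quantization in large characteristic. It generates because its endomorphism algebra has finite global dimension and $X$ is Calabi--Yau. The new problem is to show that the complex of projective $\End(E)$-modules corresponding to $\cO_X$ has only one term. This complex has no higher self-extensions. So it is enough to find a duality that fixes the complex and also fixes each indecomposable projective module.

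The usual dual will not do, since it moves the summands of $E$. We use a Hermitian dual instead. We present $X$ as a Hamiltonian reduction of a singular symplectic cone $W$ by a one-dimensional torus. By a recent preprint of Odaka \cite{Od}, the cone $W$ is hyperk\"ahler; this is our one substantial analytic input, and we state what we use as Theorem \ref{odaka}. Rotating the complex structure gives an antilinear automorphism $\rho$ that is homotopic to the identity on a deformation of $X$. The duality $G\mapsto\rho^*G^\vee$ therefore acts trivially on $K$-theory. It preserves $E$ because our quantization is canonical, and so it fixes each summand (Proposition \ref{selfdual}). To see that it also fixes the complex of $\cO_X$, we show that this complex is a minimal extension from the smooth locus of $Y$. That requires a vanishing theorem in top degree (Theorem \ref{vanishing}), which we prove by a slope estimate.

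Section \ref{criterion section} gives the abstract criterion. Section \ref{real section} takes place over $\C$, and Sections \ref{char p section} and \ref{duality section} in characteristic $p$. An appendix (Section \ref{appendix}) contains the computations with degrees that are used in the body of the paper.

\section{Summands of Tilting Bundles}\label{criterion section}
In this section we recall how tilting bundles deform, and we give a criterion for one of them to contain the structure sheaf.

\subsection{Completion and Lifting}
Let $Z$ be a regular scheme, projective over a noetherian affine scheme. If $E$ is a tilting bundle on $Z$, then so is $E^\vee$. The functor $R\Gamma(E\otimes-)$ identifies $D^b(Z)$ with the bounded derived category of finitely generated left $\End(E)$-modules, all of whose objects are perfect.

Suppose that $Z$ is $\Gm$-equivariantly projective over $\Spec B$, where $B$ is nonnegatively graded and finitely generated over $B_0$. When $B_0$ is a field, a hat denotes base change to the completion of $B$ at the vertex. Thus $\wh Z$ is a scheme, not a formal scheme.

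\begin{lemma}[{\cite[\S6]{BK1}, \cite[Theorem 1.8]{Ka1}, \cite[Appendix]{BF}}]\label{lifting}
Let $B_0$ be an algebraically closed field or the ring of Witt vectors of such a field, and let $Z$ be smooth over $B_0$.
\begin{enumerate}
\item If $B_0$ is a field, every vector bundle on $\wh Z$ without higher self-extensions comes from an equivariant vector bundle on $Z$. The latter is tilting if the former is.
\item Let $u\in B$ be a homogeneous nonunit that cuts out a regular divisor in $Z$. Every equivariant tilting bundle on that divisor extends, summand by summand, to an equivariant tilting bundle on $Z$.
\end{enumerate}
\end{lemma}

\subsection{A Criterion for a Trivial Summand}
Now let $B$ be a complete local Gorenstein normal domain. Let $\pi:Z\to\Spec B$ be a projective birational morphism from a regular scheme, with $R\pi_*\cO=\cO$ and $\pi^!\cO\cong\cO$. Write $d(y)$ for the dimension of the fiber over a point $y$, and assume that $2d(y)\le\dim B_y$ for all $y$. Let $U$ be the open set over which $\pi$ is an isomorphism, and let $\rho$ be an automorphism of the scheme $\Spec B$ preserving $U$. For a vector bundle $G$ on $U$ put $\D G=\rho^*G^\vee$. We consider two conditions on a tilting bundle $E$ on $Z$.
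\begin{enumerate}
\item[(C1)] Every indecomposable summand $E_j$ of $E$ satisfies $\D(E_j|_U)\cong E_j|_U$.
\item[(C2)] For every $y\notin U$, the stalks of $R^{d(y)}\pi_*E$ and $R^{d(y)}\pi_*E^\vee$ at $y$ vanish.
\end{enumerate}

\begin{prop}\label{criterion}
If $E$ satisfies {\rm(C1)} and {\rm(C2)}, then $\cO_Z$ is a direct summand of $E$.
\end{prop}

The proof combines the uniqueness of minimal extensions of perverse coherent sheaves \cite{AB} with an argument familiar for algebras with a simple-preserving duality (cf.\ \cite{MO}).

\begin{proof}
The algebra $\Lambda=\End(E)$ is semiperfect. It is maximal Cohen--Macaulay over $B$ by Grothendieck duality, so $\Lambda=\End(E|_U)$. Write $E=\bigoplus E_j$, with primitive idempotents $e_j\in\Lambda$. Condition (C1) gives a $\rho$-semilinear isomorphism $\psi:E^\vee|_U\to E|_U$ that carries each $E_j^\vee$ to $E_j$. The formula $\psi(\xi x)=x^\dagger\psi(\xi)$ defines a $\rho$-semilinear anti-automorphism $\dagger$ of $\Lambda$ with $e_j^\dagger=e_j$.

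Let $P=R\Gamma(E)$ be the perfect complex corresponding to $\cO_Z$. Then $\RHom_\Lambda(P,\Lambda)=R\Gamma(E^\vee)$. Let $P'$ be this complex of right modules, made into a complex of left modules by $\dagger$. The map $\psi$ identifies $P'$ with $P$ over $U$. We claim that this isomorphism extends.

Let $y\notin U$, and put $c=\dim B_y$ and $q=\lfloor c/2\rfloor$. By (C2), the complexes $R\Gamma(E)_y$ and $R\Gamma(E^\vee)_y$ lie in degrees $\le q-1$. They are dual to each other over $B_y$. By local duality, their local cohomology at $y$ lies in degrees $\ge c-q+1\ge q+1$. Since $\rho$ preserves $U$ and heights, both $P$ and $P'$ satisfy these bounds at every $y\notin U$. Hence, for $Q,Q'\in\{P,P'\}$,
\[
R\Gamma_y\big(\RHom_\Lambda(Q,Q')_y\big)=\RHom_{\Lambda_y}(Q_y,R\Gamma_yQ'_y)\in D^{\ge2}.
\]
It follows that $\RHom_\Lambda(Q,Q')$ has no local cohomology in degrees $\le1$ along the complement of $U$. So restriction to $U$ is bijective on $\Hom(Q,Q')$, and $P\cong P'$.

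Represent $P$ by a minimal complex $P^a\to\dots\to P^b$ of projectives, with nonzero end terms. Since $\dagger$ fixes every $e_j$, the complex $P'$ is represented by a minimal complex whose term in degree $l$ is isomorphic to $P^{-l}$. Minimal complexes are unique, so $a=-b$ and $P^{-b}\cong P^b$. Such an isomorphism defines a chain map $P\to P[2b]$. It is not null-homotopic, because the differentials lie in the radical. Thus $H^{2b}(Z,\cO_Z)\ne0$, which forces $b=0$. So $P$ is projective, and $\cO_Z$ is a summand of $E^\vee$, hence of $E$.
\end{proof}

\section{Hamiltonian Reduction and Real Structures}\label{real section}
Fix a conical symplectic resolution $\pi:X\to Y$ of dimension $2n$. We may assume that $\pi$ is not an isomorphism. Recall that $Y$ is Gorenstein with rational singularities \cite{Be}, that $\pi$ is semismall \cite{Ka2}, and that $\pi$ is an isomorphism exactly over $Y^{\reg}$.

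\subsection{A Cone over the Twistor Deformation}
Fix an ample line bundle $L$ on $X$. Restricting the universal Poisson deformation to the line spanned by $c_1(L)$ gives the following; see \cite[\S2]{BPW} and \cite[\S2.1]{Lo3} for summaries.

\begin{prop}[{\cite[\S2.1]{Ka1}, \cite{Na2}}]\label{twistor}
There are $\Gm$-equivariant morphisms $\fX\to\fY\xrightarrow{t}\A^1$ with fiber $\pi$ over $0$, where $\fY$ is a normal affine cone, such that:
\begin{enumerate}
\item $\fX\to\A^1$ is smooth and topologically trivial. The map $\fX\to\fY$ is projective, and is an isomorphism over $\fU=\fY\smallsetminus Y^{\sing}$.
\item $L$ extends to an equivariant ample line bundle on $\fX$. Let $W^+=\Spec_{\fX}\bigoplus_{m\in\Z}L^m$, a torsor over $\fX$ for a one-dimensional torus $T$. Then $W^+$ has a $T$-invariant symplectic form $\omega$ with moment map $t$, of positive $\Gm$-weight, whose reduction at $t=0$ is the form on $X$.
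\item There is a second resolution $\fX^-\to\fY$ as in {\rm(1)} on which the strict transform of $L^{-1}$ is ample. Its zero fiber $X^-$ is a symplectic resolution of $Y$.
\end{enumerate}
\end{prop}

Write $X_1\subset\fU$ for the fiber of $\fX$ over $t=1$. Put
\[
R=\bigoplus_{m\in\Z}R_m,\qquad R_m=\Gamma(\fX,L^m)=\Gamma(\fX^-,L^m),\qquad W=\Spec R.
\]
We call $m$ the {\em weight}, and choose signs so that $\{t,f\}=mf$ for $f\in R_m$. The ring $R$ is normal. It is finitely generated, because its nonnegative and nonpositive parts are section rings of ample line bundles. The locus where some function of positive weight is nonzero is $W^+$. The locus $W^-$ where some function of negative weight is nonzero is a $T$-torsor over $\fX^-$. So $W^\circ=W^+\cup W^-$ is smooth, and its complement is the fixed locus $W^T$.

\begin{lemma}\label{cone}
The locus $W^T$ has codimension at least $4$ in $W$, and $(W,\omega)$ has symplectic singularities. In particular $W$ is Cohen--Macaulay. Some cocharacter of $T\times\Gm$ contracts $W$ to a point.
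\end{lemma}
\begin{proof}
The locus $W^T$ is cut out in $\fY$ by $\sum_{m>0}R_mR_{-m}$. It lies in $Y^{\sing}$, because $L$ is invertible on $\fU$. So it has dimension at most $2n-2$, while $\dim W=2n+2$. The complement of $W^+$ has codimension at least $2$, so $\omega$ extends to a symplectic form on $W^{\reg}$. It extends to a resolution by \cite{Fl}.

The vertex of $\fY$ lies in $W^T$, since no positive power of $L$ is trivial on $\pi^{-1}(0)$. So $T\times\Gm$ has a fixed point in $W$, and it has only constant invariants. Its cone of weights on $R$ is therefore strictly convex.
\end{proof}

\subsection{The Hyperk\"ahler Metric}
Let a torus act on an affine variety. A {\em Reeb vector} is a real cocharacter $\xi$ that is positive on all nonconstant homogeneous functions. We write $\TT_c$ for the maximal compact subgroup of a torus $\TT$.

\begin{thm}[{\cite[Theorems 1.1 and 1.2, Corollary 1.3, Lemma 2.1]{Od}}]\label{odaka}
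Every germ of a symplectic singularity is analytically isomorphic to the germ at the vertex of an affine symplectic variety $(C,\omega_C)$ with the following properties.
\begin{enumerate}
\item A torus $T_\xi$ acts on $C$ with a Reeb vector $\xi$, and $\omega_C$ is $T_\xi$-homogeneous of $\xi$-degree $2$.
\item For any torus $\TT\supseteq T_\xi$ acting on $C$, there is a $\TT_c$-invariant K\"ahler cone metric on $C^{\reg}\smallsetminus\{0\}$, with dilations given by $\xi$, for which $\omega_C$ is parallel.
\item The radius $r$ of this metric lies between two positive constant multiples of a continuous proper function on $C$, homogeneous of degree one and positive off the vertex.
\end{enumerate}
\end{thm}

We need this structure on $W$ itself, compatibly with $T$ and $\omega$. We obtain it by Moser's method (cf.\ \cite{Na1}).

\begin{lemma}\label{metric}
There is a torus $\TT\supseteq T$ acting on $W$, with a Reeb vector $\xi$, and a $\TT_c$-invariant hyperk\"ahler cone metric $g$ on $W^\circ$, with dilations given by $\xi$. Its complex structures $I,J,K$ can be chosen so that $I$ is the given one and $\omega=\omega_J+i\omega_K$. Its radius is as in Theorem \ref{odaka}{\rm(3)}.
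\end{lemma}
\begin{proof}
Identify the completions of $W$ and $C$ at their vertices. Both $\omega$ and $\omega_C$ are exact, being homogeneous of nonzero degree for their own gradings. Write $\omega_C-\omega=d\alpha$ and $\omega_s=\omega+s\,d\alpha$. Stratify by iterated singular loci, and let $\Sigma$ be the stratum through the vertex. Every vector field is tangent to $\Sigma$, and $\Sigma$ is a symplectic leaf for both $\omega$ and $\omega_C$ \cite[Theorem 2.3]{Ka2}. So for all $s$ outside a finite subset of $\C\smallsetminus\{0,1\}$, the form $\omega_s$ is nondegenerate and its Hamiltonian fields span $T_0\Sigma$. Choose a path from $0$ to $1$ avoiding that subset. Along it, the field $-\omega_s^{-1}(\alpha)$ can be corrected by a Hamiltonian field, continuously in $s$, so that it vanishes at the vertex. Its flow then exists modulo every power of the maximal ideal, and it matches $\omega$ with $\omega_C$.

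So we may assume that $\omega=\omega_C$. The automorphisms of $\wh R$ that preserve $\omega$ up to a scalar form an extension of a linear algebraic group by a pro-unipotent group. Maximal tori in such a group are conjugate. After a conjugation, the images of $T\times\Gm$ and $T_\xi$ therefore lie in one torus $\TT$. The weight spaces of both subtori are finite-dimensional, so the $\TT$-finite vectors in $\wh R$ form both $R$ and $\C[C]$. Thus $W=C$, and Theorem \ref{odaka} gives a $\TT_c$-invariant metric $g$ for which $\omega$ is parallel.

Write $\operatorname{Re}\omega=g(H\cdot,\cdot)$. The operator $H$ is parallel, skew and invertible, and it anticommutes with $I$. So $J=H(-H^2)^{-1/2}$ and $K=IJ$ make $g$ hyperk\"ahler. The holomorphic form $\omega_J+i\omega_K$ is $\TT$-homogeneous, hence algebraic, with the same character as $\omega$. Apply Moser's method to these two forms, with $\alpha$ homogeneous. The vector field is now $\TT$-invariant, so its flow consists of $\TT$-equivariant algebraic automorphisms of $W$. Pulling back $g$ by one of them gives the lemma.
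\end{proof}

\subsection{The Real Structure}
A hyperk\"ahler cone has an infinitesimal action of $Sp(1)$. Our metric is incomplete, so we must check that this action integrates (cf.\ \cite[\S6.4]{NO}).

\begin{prop}\label{real}
The grading of $R$ by $\xi$ is integral. There is an antilinear automorphism $\dagger$ of $R$, preserving this grading, with
\[
R_m^\dagger=R_{-m},\qquad \{f^\dagger,f'^\dagger\}=-\{f,f'\}^\dagger,\qquad t^\dagger=t.
\]
The antiholomorphic map that it induces on $X_1$ is homotopic to the identity.
\end{prop}
\begin{proof}
Let $e=r\partial_r$, so that $\nabla e=\operatorname{id}$. Let $v$ generate $T_c$; it is a Killing field that preserves $I,J,K$ and has no zeros on $W^\circ$. The fields $Ie,Je,Ke$ are Killing and span a copy of $\mathfrak{sp}(1)$. They rotate $I,J,K$, and they preserve $e$, $r$ and $v$. Hence they rotate the functions $\mu_Q=g(Qe,v)$, for $Q=I,J,K$, and preserve the norm of $\mu=(\mu_I,\mu_J,\mu_K)$. Up to a constant factor, $\mu$ is the hyperk\"ahler moment map of $T_c$. So $\mu_J+i\mu_K$ is a nonzero constant multiple of $t$. For $w\in W^\circ$ and real $u$, put
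\[
\phi_w(u)=r^2(\exp(u)\cdot w),\qquad \exp(u)\in T.
\]
This function is strictly convex, because $r^2$ is an invariant K\"ahler potential. Its derivative at $0$ is a fixed nonzero multiple of $\mu_I(w)$.

We claim that $\mu(w)\to0$ as $w$ tends to a point $w_0\in W^T$. Certainly $t(w)\to0$. Let $c$ bound $r^2$ near $w_0$. Since $w_0$ is fixed, for any $l>0$ we have $0\le\phi_w\le c$ on $[-l,l]$ once $w$ is close enough to $w_0$. Convexity then gives $|\phi_w'(0)|\le c/l$, which proves the claim.

It follows that the common level sets of $r$ and $|\mu|$ in $W'=\{w\in W^\circ:\mu(w)\neq0\}$ are compact. So our three fields are complete on $W'$, and they integrate to an action of $Sp(1)$. In particular the flow of $Ie$ has period $2\pi$, which is the integrality assertion.

Let $\rho$ be the flow of $Ke$ at time $\pi/2$. It reverses $I$ and $J$ and fixes $K$. So it is antiholomorphic, and $\rho^*\omega=-\overline\omega$. It commutes with $T_c$ and with dilations. For homogeneous $f\in R$, put $f^\dagger=\overline{f\circ\rho}$. This function is holomorphic on $W'$ and bounded by a constant times a power of $r$. It extends across $W^\circ\smallsetminus W'$, which is a real submanifold of codimension $3$, and then across $W^T$ by normality. Being homogeneous, it is regular. This defines $\dagger$ and gives the first two formulas. They imply that $t^\dagger$ is a moment map of degree $2$ for $T$, so $t^\dagger=t$.

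The $T$-orbits in $t^{-1}(1)$ are closed in $W$, so $\phi_w$ is proper for $w\in t^{-1}(1)$. Hence $N=\{\mu_I=0,\ t=1\}$ satisfies $N/T_c\cong X_1$. The set $N$ is a nonzero level set of $\mu$, and $\rho$ preserves it. So the level lies on the $K$-axis, and the whole flow of $Ke$ preserves $N$. This flow gives the homotopy.
\end{proof}

From now on, {\em degree} and the action of $\Gm$ refer to $\xi$. This action descends to $\fX$ and $X$, contracts $\fY$, and gives $\omega$ and $t$ degree $2$. We let $\sigma$ be the action of $i\in\Gm$. We let $\rho$ be the antilinear automorphism of the scheme $\fY$ defined by $\dagger$. It preserves $\fU$, and we put $\D G=\rho^*G^\vee$ for vector bundles on $\rho$-stable open sets.

\begin{lemma}\label{reference}
There are a tilting bundle $V=\bigoplus_aV_a$ on $\fX$, complexes $\cS_a\in D^b(\fX)$ supported on $\pi^{-1}(0)$, and coherent sheaves $V'_a$ on $\fX$, such that:
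\begin{enumerate}
\item $\RHom(V_a,\cS_b)=\C^{\delta_{ab}}$, and the modules $\RHom(V,\cS_b)$ are all the simple $\End(V)$-modules supported at the vertex;
\item $V'_a|_{\fU}\cong\D(V_a|_{\fU})$, and $\chi(V'_a,\cS_b)=\delta_{ab}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite[Theorem 1.4]{Ka1} there is a tilting bundle on $\wh X$. Apply Lemma \ref{lifting} to its distinct indecomposable summands to get the $V_a$. Let the $\cS_b$ correspond to the simple modules, and let $V'_a$ be any coherent extension of $\D(V_a|_{\fU})$.

A Hermitian metric identifies the conjugate dual of a complex vector bundle with the bundle itself. So, topologically, $V'_a|_{X_1}$ is the pullback of $V_a|_{X_1}$ by the continuous map underlying $\rho$. By Proposition \ref{real}, the Chern characters of $V_a$ and $V'_a$ agree on $X_1$. They then agree on $\fX$, because $X_1\subset\fX$ is a homotopy equivalence. Now apply Riemann--Roch.
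\end{proof}

\subsection{Quantum Hamiltonian Reduction}
A {\em filtered quantization} of $R$ is a filtered algebra $A$ with $[F_jA,F_lA]\subseteq F_{j+l-2}A$ and a graded Poisson isomorphism $\gr A\cong R$. The singular locus of $W$ has codimension at least $4$. So filtered quantizations are classified by their periods in $H^2(W^{\reg},\C)$ \cite[\S3]{Lo2}. Passing to the opposite algebra, and twisting by $\sigma$, negates the period \cite[\S2.3]{Lo1}. Hence there is a unique quantization $A$ for which $\sigma$ lifts to a filtered anti-automorphism.

\begin{lemma}\label{symmetries}
The algebra $A$ has the following structures.
\begin{enumerate}
\item A weight grading $A=\bigoplus A_m$, and a weight-preserving anti-automorphism $\tau$ with $\tau^4=1$, lifting the weight grading of $R$ and $\sigma$.
\item An antilinear anti-automorphism $\dagger$ lifting that of $R$, with $A_m^\dagger=A_{-m}$ and $\tau(a^\dagger)=(\tau^{-1}a)^\dagger$.
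\item A lift $h\in F_2A_0$ of $t$ with $\tau h=-h$, $h^\dagger=h$, and $[h,a]=ma$ for $a\in A_m$.
\end{enumerate}
\end{lemma}
\begin{proof}
By uniqueness of $A$, every element of $T\times\Z/4$ lifts to a filtered automorphism or anti-automorphism of $A$; here $\Z/4$ acts on $R$ through $\sigma$. The lifts form an extension of $T\times\Z/4$ by a unipotent algebraic group. By the Levi decomposition this extension splits, uniquely up to conjugacy. This gives (1), and shows that $A$ together with the data in (1) is unique up to isomorphism.

The complex conjugate of $A^{\mathrm{op}}$ quantizes $R$ via $\dagger$. It carries such data, namely the negated weights and $\tau^{-1}$. So it is isomorphic to $A$ compatibly with them, which gives (2).

The eigenvalue $-1$ of $\tau$ does not occur in $F_1A$. So $t$ has a unique lift $h$ with $\tau h=-h$, and uniqueness gives $h\in A_0$ and $h^\dagger=h$. The difference between $\ad h$ and the weight derivation lowers the filtration and commutes with $T$ and $\tau$. If it were nonzero, its leading term would be a $T$-invariant vector field of degree at most $-4$. There is none, by Lemma \ref{degrees}.
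\end{proof}

For $\lambda\in\Z$ put $A^\lambda=A_0/(h-\lambda)$. This is a filtered quantization of $\C[Y]$.

\begin{lemma}\label{smooth}
For $\lambda\gg0$, the algebra $A^\lambda$ has a finite resolution by finitely generated projective bimodules.
\end{lemma}
\begin{proof}
Microlocalize $A$ on $W^+$ and on $W^-$, take weight zero, and set $h=\lambda$. We obtain quantizations $\cD^+_\lambda$ of $X$ and $\cD^-_\lambda$ of $X^-$, both with global sections $A^\lambda$. The parts of weight $\pm1$ give a $(\cD^+_{\lambda+1},\cD^+_\lambda)$-bimodule quantizing $L$ and a $(\cD^-_{-\lambda-1},\cD^-_{-\lambda})$-bimodule quantizing $L^{-1}$. So increasing $\lambda$ by one changes the period of $\cD^+_\lambda\boxtimes\cD^-_{-\lambda}$ by a fixed ample class on $X\times X^-$ \cite[\S5.1]{BPW}. By \cite[Corollary B.1]{BPW}, abelian localization holds for this quantization when $\lambda\gg0$.

Since $X\times X^-$ is smooth, local and \v Cech resolutions now bound the global dimension of $A^\lambda\otimes A^{-\lambda}$ (cf.\ the proof of \cite[Theorem 1.1]{MN}, and \cite[\S1.3]{Lo3}). Finally, $\tau$ identifies $A^{-\lambda}$ with $(A^\lambda)^{\mathrm{op}}$.
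\end{proof}

\section{Quantization in Positive Characteristic}\label{char p section}
In this section we construct the tilting bundle. The construction follows \cite{BK1,BK2,Ka1} in outline. We derive it from $A$ in order to keep track of $\tau$ and $\dagger$.

\subsection{Reduction Modulo a Prime}\label{reduction}
Fix $\lambda>0$ as in Lemma \ref{smooth}. Choose a finitely generated subring $S\subset\C$ over which all the algebraic objects of Section \ref{real section} are defined. We take $S$ smooth over $\Z$, containing $i$, and stable under complex conjugation, so that $\dagger$ is defined as a semilinear map. After localizing $S$, we may assume that these objects are flat over $S$, and that the following persist in every geometric fiber:
\begin{itemize}
\item the algebraic assertions of Proposition \ref{twistor}, and the equality $\gr A=R$;
\item the conclusions of Lemmas \ref{reference}, \ref{symmetries} and \ref{smooth};
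\item $W$ is normal and Cohen--Macaulay, and $W^T$ has codimension at least $4$;
\item $Y$ is normal and Gorenstein, and $\pi$ is crepant, semismall, and an isomorphism exactly over $Y^{\reg}$;
\item $R\Gamma(\fX,\cO)=R_0$ and $R\Gamma(X,\cO)=R_0/(t)$.
\end{itemize}
The fibers of $X_S\to Y_S$ have only finitely many Hilbert polynomials with respect to $L$. Let $\Delta\geq1$ be an integer bounding the degrees of these fibers, and invert $(2\Delta\lambda)!$ in $S$.

The map $\Spec S\to\Spec(S\cap\mathbb R)$ is a connected \'etale double cover. By the Chebotarev density theorem, some maximal ideal of $S$ is stable under conjugation. Let $k$ be an algebraic closure of its residue field, and extend conjugation to an automorphism of $k$. The characteristic of $k$ satisfies
\begin{equation}\label{large}
p>2\Delta\lambda.
\end{equation}
{\em Until Section \ref{main section}, all objects are base changed to $k$, with no change of notation.} The maps $\dagger$ and $\rho$ are now semilinear for the chosen automorphism of $k$. We write $\Fr$ for the absolute Frobenius morphism.

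\subsection{Azumaya Algebras}
Let $\sA=\bigoplus_jF_jA\,\hbar^j$ be the Rees algebra, with $\deg\hbar=1$, and let $\mathsf h=h\hbar^2$. The following is proved in Section \ref{center proof}.

\begin{prop}\label{center}
There is a ring homomorphism $s$ from $R$ to the center of $\sA$ that multiplies degrees and weights by $p$ and satisfies
\[
s(f)\equiv f^p\bmod\hbar,\qquad s(t)=\mathsf h^p-\hbar^{2p-2}\mathsf h.
\]
At $\hbar=1$ it satisfies $s(f^\dagger)=s(f)^\dagger$ and $s(\sigma f)=\tau s(f)$.
\end{prop}

Via $s$, we regard $\sA$ as a finite $R[\hbar]$-algebra with $\sA/\hbar=\Fr_*R$; this twists its $k$-structure by an automorphism of $k$. Restrict the corresponding sheaf to $W^+\times\A^1$ and push it forward to $\fX\times\A^1$. We obtain a sheaf of algebras $\bigoplus_m\sB^m$, graded by weight. Each $\sB^m$ is coherent, and $\sB^{m+p}=\sB^m\otimes L$. For $l\in\Z$ put
\[
\sB^m_l=\sB^m/\sB^m(\mathsf h-l\hbar^2).
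\]
Since $s(t)=\prod_{l\in\Z/p}(\mathsf h-l\hbar^2)$, this is a sheaf on $X\times\A^1$. All these sheaves are equivariant for the action $c\cdot(x,\hbar)=(c^px,c\hbar)$ of $\Gm$.

\begin{lemma}\label{azumaya}
\mbox{}
\begin{enumerate}
\item $\sB^m$ and $\sB^m_l$ are locally free on $\fX\times\A^1$ and $X\times\A^1$ respectively. At $\hbar=0$ they are $\Fr_*L^m$ and $\Fr_*(L^m|_X)$.
\item $R\Gamma(\sB^0)=\sA_0$ and $R\Gamma(\sB^0_l)=\sA_0/(\mathsf h-l\hbar^2)$.
\item $\sA$ is Azumaya over $W^+\times(\A^1\smallsetminus0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sheaves in (1) have the stated reductions modulo $\hbar$. They have no $\hbar$-torsion, because $\hbar$ is a nonzerodivisor in $\sA$ and $t$ is one in $R$. So they are locally free near $\hbar=0$. Every nonempty closed $\Gm$-stable subset of $\fX\times\A^1$ meets $\hbar=0$, and (1) follows. Part (2) holds modulo $\hbar$, hence holds by the graded Nakayama lemma.

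For (3), work in the local ring of a point of $W^+\times0$. On a smooth variety, the algebra $\sEnd(\Fr_*\cO)$ is generated by functions and vector fields. On a symplectic variety, Hamiltonian fields suffice. By Nakayama's lemma, $\End(\sA)$ is generated by left multiplications and the operators $\hbar^{-2}\ad a$. So the cokernel of $\sA\otimes\sA^{\mathrm{op}}\to\End(\sA)$ is killed by a power of $\hbar$ near $W^+\times0$. By equivariance, the same holds on all of $W^+\times\A^1$.
\end{proof}

Let $\cB^m$ be the pullback of $\sB^m|_{\hbar=1}$ to $\wh\fX$. Here $h^p-h=t$. This equation splits over $k[[t]]$, so $\cB^0$ contains orthogonal central idempotents $e_l$, for $l\in\Z/p$, with $he_l\equiv le_l\bmod t$. We have $\cB^me_l=e_{l+m}\cB^m$. The restriction of this sheaf to $\wh X$ is the pullback of $\sB^m_l|_{\hbar=1}$, so it has rank $p^{2n}$. In particular $e_l$ vanishes nowhere, and so it is a full idempotent of the Azumaya algebra $\bigoplus\cB^m$. Descending along $T$, we find that
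\[
\cB_l=\cB^0e_l
\]
is an Azumaya algebra of rank $p^{2n}$ on $\wh\fX$, and that $\cB^le_0$ is a Morita equivalence between $\cB_l$ and $\cB_0$. On $X$ the idempotents exist without completion, so $\sB^0_l|_{\hbar=1}$ is likewise Azumaya on $X$.

\subsection{The Tilting Bundle}
Say that a vector bundle $G$ on $X$ or $\wh\fX$ has {\em slope} $\gamma$ if $c_1(G)/\operatorname{rk}G$ and $\gamma c_1(L)$ have the same degree on every curve in $\pi^{-1}(0)$. On $X$ they then have the same degree on every proper curve, since $\Gm$ degenerates such a curve into $\pi^{-1}(0)$. The canonical class of $X$ is trivial, so $\Fr_*(L^m|_X)$ has slope $m/p$ by Riemann--Roch.

\begin{prop}\label{bundle}
There is a vector bundle $\cE$ of slope $\lambda/p$ on $\wh\fX$ with $\sEnd(\cE)\cong\cB_\lambda$. Its restriction to $\wh X$ comes from an equivariant tilting bundle $E$ on $X$.
\end{prop}
\begin{proof}
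The Brauer class $\beta$ of $\cB_0$ is killed by $p^n$, so $\sigma^*\beta=\beta$ by Lemma \ref{brauer}. The anti-automorphism $\tau$ fixes $e_0$, so $\sigma^*\beta=-\beta$. As $p$ is odd, $\beta=0$. Write $\cB_0=\sEnd(\cE_0)$.

Using $\tau$ again, we get $\sigma^*\cE_0^\vee\cong\cE_0\otimes N$ for a line bundle $N$. The element $\sigma$ lies in a connected group, so numerically $p^nc_1(N)=-2c_1(\cE_0)$. Twisting $\cE_0$ by $\det\cE_0\otimes N^{(p^n+1)/2}$, we may assume that it has slope $0$. Put $\cE=\cB^\lambda e_0\otimes_{\cB_0}\cE_0$. Then $\sEnd(\cE)=\cB_\lambda$ and $\cE\otimes\cE_0^\vee=\cB^\lambda e_0$. By Lemma \ref{azumaya}(1), the last bundle has slope $\lambda/p$, and so does $\cE$.

The Azumaya algebra $\sB^0_\lambda|_{\hbar=1}$ on $X$ has no higher cohomology. Its algebra of sections is $A^\lambda$, which has finite global dimension by Lemma \ref{smooth}. Now $X$ is smooth, connected and proper over an affine variety, with trivial canonical class. Under these hypotheses, $R\Gamma$ is a derived equivalence between modules over the Azumaya algebra and modules over its sections \cite[Proposition 2.2]{BK1}. So the Azumaya algebra generates all its twists by powers of $L$, and this remains true on $\wh X$. Hence $\cE|_{\wh X}$ is tilting. Now apply Lemma \ref{lifting}(1).
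\end{proof}

\section{Duality and Vanishing}\label{duality section}
We now verify conditions (C1) and (C2) for the bundle $\cE|_{\wh X}$.

\subsection{Self-Duality of the Summands}

\begin{lemma}\label{K}
The restriction maps
\[
K_0(\wh X)\longleftarrow K_0(\wh\fX)\longrightarrow K_0(\wh\fX[t^{-1}])
\]
are isomorphisms of free abelian groups, and $\D$ acts trivially on the last group.
\end{lemma}
\begin{proof}
The bundle $V$ of Lemma \ref{reference} is tilting on $\wh\fX$ and on $\wh X$. Its two endomorphism rings are semiperfect, with the same simple modules. So the first two groups are free on the classes $[V_a]$. The second map is surjective. Its kernel is the image of $K_0(\wh X)$, which is spanned by the classes $[V_a/tV_a]=0$. Finally, pairing with the $\cS_b$ shows that $[V'_a]=[V_a]$, and $V'_a$ restricts to $\D V_a$ where $t\ne0$.
\end{proof}

\begin{prop}\label{selfdual}
The bundle $\cE|_{\wh X}$ satisfies {\rm(C1)}.
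\end{prop}
\begin{proof}
Over $\wh\fU$, the algebra $\cB_\lambda$ is the sheaf associated with $\wh A_0e_\lambda$, by Lemma \ref{azumaya}(2). The anti-automorphism $\dagger$ preserves $A_0$ and fixes $h$, so it fixes $e_\lambda$. It therefore identifies $\sEnd(\D\cE)$ with $\sEnd(\cE)$ on $\wh\fU$. Hence $\D\cE\cong\cE\otimes N$ on $\wh\fU$ for some line bundle $N$, which extends to the regular scheme $\wh\fX$.

By Lemma \ref{K}, we have $[\cE]([N]-1)=0$ in the torsion-free ring $K_0(\wh\fX)$. The class $[\cE]$ is the sum of $p^n$ and a nilpotent element. So $[N]=1$, and taking determinants shows that $N$ is trivial.

The complement of $\wh\fU$ in $\wh\fX$ has codimension at least $2$, so restriction to $\wh\fU$ is fully faithful on vector bundles. By the Krull--Schmidt theorem, $\D$ permutes the restrictions of the indecomposable summands $\cE_j$ of $\cE$. Since $H^1(\sEnd\,\cE)=0$, we have $\End(\cE|_{\wh X})=\End(\cE)/t$. So the distinct $\cE_j$ restrict to the distinct indecomposable summands of the tilting bundle $\cE|_{\wh X}$, and these have distinct classes in $K_0(\wh X)$. By Lemma \ref{K} the permutation is trivial. Now restrict to $t=0$.
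\end{proof}

\subsection{Slopes of Sheaves on a Fiber}
Fix a closed point $y\in Y$ whose scheme-theoretic fiber $X_y$ has dimension $d\ge1$. For a coherent sheaf $\cG$ on $X$, supported set-theoretically on $X_y$, write
\[
\chi(\cG\otimes L^m)=a_0(\cG)\frac{m^d}{d!}+a_1(\cG)\frac{m^{d-1}}{(d-1)!}+\cdots.
\]
Then $a_0\in\Z_{\ge0}$ and $a_1\in\frac12\Z$. If $a_0=0$, then $a_1\ge0$. If $a_0>0$, put $\nu=a_1/a_0$. We have
\begin{equation}\label{rules}
\nu(\cG\otimes G)=\nu(\cG)+\gamma,\qquad \nu(\Fr_*\cG)=\nu(\cG)/p,\qquad \nu(\Fr^*\cG)=p\,\nu(\cG),
\end{equation}
where $G$ is any vector bundle of slope $\gamma$. The first formula is Riemann--Roch, and the second is the projection formula. The third follows from them, since $\Fr_*\Fr^*\cG=\cG\otimes\Fr_*\cO_X$.

\begin{lemma}\label{positive}
Let $Z\subset X$ be a closed subscheme of dimension $d$ supported on $X_y$. Then $\nu(\cO_Z)\ge1/(2\Delta)$.
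\end{lemma}
\begin{proof}
Let $\nu_0$ be the least value of $\nu$ on $d$-dimensional quotients of $\cO_{X_y}$. It is attained by some $\cO_{Z_0}$, by the Harder--Narasimhan filtration. If $Z$ is any closed subscheme supported on $X_y$, the $\mathfrak m_y$-adic filtration of $\cO_Z$ refines to a finite filtration whose factors are quotients of $\cO_{X_y}$. Hence
\begin{equation}\label{bound}
a_1(\cO_Z)\ge\nu_0\,a_0(\cO_Z).
\end{equation}
Apply this to $\cO_{Z_l}=(\Fr^l)^*\cO_{Z_0}$. By \eqref{rules} we get $p^l\nu_0\ge\nu_0$, so $\nu_0\ge0$.

Suppose that $\nu_0=0$, so that $a_1(\cO_{Z_l})=0$ for all $l$. Since $\pi$ is birational and $Y$ is affine, there is a nonzero map $L\to\cO_X$. For $l\gg0$, the composite $L\to\cO_{Z_l}$ is nonzero at the generic point of a $d$-dimensional component of $Z_0$. Its image has the form $L\otimes\cO_{Z'}$ with $\dim Z'=d$, so it has $a_1>0$ by \eqref{rules} and \eqref{bound}. Its cokernel has $a_1\ge0$ by \eqref{bound}. This is a contradiction.

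So $\nu_0>0$. The lemma follows from \eqref{bound}, because $a_1(\cO_{Z_0})\in\frac12\Z$ and $a_0(\cO_{Z_0})\le a_0(\cO_{X_y})\le\Delta$.
\end{proof}

\subsection{Vanishing in Top Degree}

\begin{thm}\label{vanishing}
We have $H^d(X_y,E)=H^d(X_y,E^\vee)=0$. Consequently $\cE|_{\wh X}$ satisfies {\rm(C2)}.
\end{thm}
\begin{proof}
Let $G$ be $E$ or $E^\vee$, and suppose that $H^d(X_y,G)\ne0$. By Serre duality there is a nonzero map $G\to\sExt^{2n-d}(\cO_{X_y},\cO_X)$. Its image $\cG$ is an $\cO_{X_y}$-module, pure of dimension $d$. Put $\cG'=\sExt^{2n-d}(\cG,\cO_X)$. By purity, the higher $\sExt$ sheaves of $\cG$ have dimension at most $d-2$. Serre duality and the triviality of $\omega_X$ then give $\nu(\cG')=-\nu(\cG)$. The natural map $\cO_{X_y}\to\cG'$ is surjective at all points of dimension $d$. So $\nu(\cG')\ge1/(2\Delta)$ by Lemma \ref{positive}. Using \eqref{large} and \eqref{rules}, we get
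\[
\nu(\cG\otimes G^\vee)\le-\frac1{2\Delta}+\frac\lambda p<0.
\]
The sheaf $\cG\otimes G^\vee$ is a quotient of $\sEnd(E)|_{X_y}$ by a one-sided ideal. We will degenerate this quotient to $\hbar=0$.

Over the field $k((c))$, the point $c^py$ of $Y$ factors through $\wh Y$. Above $\wh Y$ we have $\sEnd(E)\cong\sB^0_\lambda|_{\hbar=1}$. Since $E$ is equivariant, we obtain a quotient of $\sB^0_\lambda$ by a one-sided ideal on the fiber over $(c^py,1)$, with the same Hilbert polynomial. Since $\sB^0_\lambda$ is equivariant, we may move this quotient to the fiber over $(y,c^{-1})$.

The quotients of $\sB^0_\lambda|_{X_y\times\A^1}$ by one-sided ideals, with this Hilbert polynomial, form a closed subscheme of a relative Quot scheme. It is projective over $\A^1$, and we have just shown that it dominates $\A^1$. So it has a point over $\hbar=0$. There $\sB^0_\lambda$ is the commutative algebra $\Fr_*\cO_X$. The quotient is thus $\Fr_*\cO_Z$ for a $d$-dimensional subscheme $Z$ supported on $X_y$. By \eqref{rules} we have $\nu(\cO_Z)<0$, contrary to Lemma \ref{positive}.

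The top direct image commutes with base change. So $R^{d(y)}\pi_*G$ vanishes at every closed point $y$ with $d(y)\ge1$. Any point of $Y$ specializes to a closed point with the same fiber dimension, so the same holds at all such points, closed or not. Flat base change to $\wh Y$ gives (C2).
\end{proof}

\section{The Tilting Theorem}\label{main section}

\subsection{Proof of Theorem \ref{main}}\label{main proof}
By Section \ref{reduction}, the morphism $\wh X_k\to\wh Y_k$ satisfies the standing hypotheses of Proposition \ref{criterion}. The bundle $\cE|_{\wh X_k}$ is tilting by Proposition \ref{bundle}. Condition (C1) holds by Proposition \ref{selfdual}, and condition (C2) by Theorem \ref{vanishing}. So the structure sheaf is a direct summand. Applying Lemma \ref{lifting}(1) to a complement, we obtain an equivariant tilting bundle $\cO\oplus E'_k$ on $X_k$.

Let $\mathbb O$ be the ring of Witt vectors of $k$. Since $S$ is smooth over $\Z$, the map $S\to k$ lifts to a map $S\to\mathbb O$. We can make the lift injective, by sending \'etale coordinates to algebraically independent elements. By Lemma \ref{lifting}(2), with $u=p$, our bundle extends to a tilting bundle $\cO\oplus E'_{\mathbb O}$ on $X_{\mathbb O}$. An algebraic closure of the fraction field of $\mathbb O$ has the same transcendence degree over $S$ as $\C$ does. So it is isomorphic to $\C$ as an $S$-algebra. Base change along this isomorphism gives a tilting bundle $\cO_X\oplus E'$ on the original variety $X$. \qed

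\subsection{Proofs of the Corollaries}\label{cor proofs}
Let $E=\cO_X\oplus E'$ be as in Theorem \ref{main}. Put $\Lambda=\End(E)$, and let $e\in\Lambda$ be the projection onto $\cO_X$.

\begin{proof}[Proof of Corollary \ref{nccr}]
By Grothendieck duality, $\Lambda$ is a maximal Cohen--Macaulay $\C[Y]$-module. So is its summand $M=\Lambda e=\Gamma(E)$, which has $e\Lambda e=\C[Y]$ as a summand. The map $\Lambda\to\End(M)$ is a map of reflexive modules that is an isomorphism over $Y^{\reg}$, so it is an isomorphism. Since $E$ is tilting and $X$ is smooth, $\Lambda$ has finite global dimension and is derived equivalent to $X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{verdier}]
The equivalence $R\Gamma(E\otimes-)$ identifies $R\pi_*$ with the exact functor $N\mapsto eN$. This functor exhibits finitely generated $e\Lambda e$-modules as a Serre quotient of finitely generated $\Lambda$-modules. A Serre quotient induces a Verdier quotient of bounded derived categories \cite[Theorem 3.2]{Mi}.
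\end{proof}

\section{Appendix: Degrees and the Cartier Operator}\label{appendix}
This section proves three technical statements used above. Degrees refer to the grading of Proposition \ref{real}.

\subsection{Bounds on Degrees}
The following lemma holds both over $\C$ and over $k$. It is an instance of the weight estimates of \cite{Te}. We write $\Theta$ for the tangent sheaf.

\begin{lemma}\label{degrees}
The $T$-invariant parts of $H^0(W^+,(\Omega^1)^{\otimes j})$ and $H^1(W^+,\Omega^1)$ lie in degrees $\ge0$. Hence the $T$-invariant parts of $H^0(W^+,\Theta)$, $H^0(W^+,\Theta\otimes\Omega^1)$ and $H^1(W^+,\Theta)$ lie in degrees $\ge-2$.
\end{lemma}
\begin{proof}
The sheaf $\Omega^1_{W^+}$ descends to a bundle $\cQ$ on $\fX$, an extension of $\cO$ by $\Omega^1_{\fX}$. The Bia\l ynicki-Birula strata cover $\fX$, and each stratum $\Sigma$ is an affine bundle over a fixed component $F$. Suppose that an equivariant bundle on $\Sigma$ has only nonnegative degrees along $F$. Then its cohomology on $\Sigma$ lies in nonnegative degrees.

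This applies to $\cQ^{\otimes j}$ on the open stratum, which settles $H^0$. The group $H^1(\fX,\cQ)$ is built from the cohomology of the open stratum and from the first local cohomology along the other strata. Only strata of codimension one contribute to the latter, through the sections of $\cQ|_\Sigma\otimes N^l$ for $l\ge1$, where $N$ is the normal bundle. Along $F$, the only negative degree of $\cQ$ is that of $N^{-1}$. So these bundles also have nonnegative degrees along $F$.

The last assertion follows because $\omega$ has degree $2$.
\end{proof}

\subsection{Proof of Proposition \ref{center}}\label{center proof}
Define an anti-automorphism $\theta$ of $\sA$ by $\theta(a\hbar^j)=i^{-j}\tau(a)\hbar^j$. It has order $4$, it is the identity modulo $\hbar$, and $\theta(\hbar)=i^{-1}\hbar$. We will show that there is a {\em unique} ring homomorphism $s$ from $R$ to the $\theta$-invariant central elements that multiplies degrees and weights by $p$ and lifts $f\mapsto f^p$.

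For $N\ge1$, consider the $\theta$-invariant elements $z\in\sA$ with $[z,\sA]\subseteq\hbar^{N+2}\sA$ whose homogeneous components have degree and weight divisible by $p$. Let $Z_N$ be their image in $\sA/\hbar^N$. It is a commutative ring. Since $R$ is normal and generically symplectic, its Poisson center is $R^p$. Hence $Z_1=R^p$, and
\begin{equation}\label{kernel}
\ker(Z_{N+1}\to Z_N)=
\begin{cases}\hbar^NR^p&\text{if }4p\mid N,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
Suppose that $s_N:R\to Z_N$ has been constructed. We lift it in two steps.

\smallskip
{\em Step 1: each element of $s_N(R)$ lifts to $Z_{N+1}$.}
Let $f$ be homogeneous of degree $j$, and let $z$ be a homogeneous $\theta$-invariant representative of $s_N(f)$. The derivation $\hbar^{-N-2}\ad z$ reduces to a Poisson derivation of $R$. This corresponds to a closed $1$-form $\beta_f$ on $W^\circ$, of degree $pj-N$. Changing $z$ by $\hbar^Na$ changes $\beta_f$ by the differential of the symbol of $a$. So $s_N(f)$ lifts if and only if $\beta_f\in dR$.

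By the depth of $W$ along $W^T$, we have $H^1(W^\circ,\cO)=0$. So a locally exact $1$-form on $W^\circ$ is exact. The obstruction is therefore $\mathsf C(\beta_f)$, where $\mathsf C$ is the Cartier operator. The Leibniz rule and the identity $\mathsf C(f^p\beta)=f\,\mathsf C(\beta)$ show that $f\mapsto\mathsf C(\beta_f)$ is a derivation. That is, it is a $T$-invariant section of $\Theta\otimes\Omega^1$. It vanishes unless $p\mid N$, and then it has degree $-N/p$.

Applying $\theta$ to $[z,a]$ gives $\beta_f=i^{-N}\beta_f$. So the obstruction vanishes unless $4p\mid N$. In that case it has degree at most $-4$, and it vanishes by Lemma \ref{degrees}.

\smallskip
{\em Step 2: the homomorphism $s_N$ lifts uniquely.}
By \eqref{kernel}, we may assume that $4p\mid N$. Divide degrees and weights by $p$. By Step 1, the ring $R\times_{Z_N}Z_{N+1}$ is then a bigraded square-zero extension of $R$ by a free module with one generator, of degree $N/p$ and weight $0$. This extension is the ring of sections of its restriction to $W^+$, because $\Gamma(W^+,\cO)=R$. On the smooth variety $W^+$ it splits locally. Existence and uniqueness of a bigraded splitting are governed by the $T$-invariant parts of $H^1(W^+,\Theta)$ and $H^0(W^+,\Theta)$ in degree $-N/p\le-4$. Both vanish by Lemma \ref{degrees}.

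\smallskip
The maps $s_N$ stabilize in each degree, and this defines $s$. Uniqueness gives compatibility with $\dagger$, since $\dagger$ conjugates $\theta$ to $\theta^{-1}$. Invariance under $\theta$ gives $\tau s=s\sigma$ at $\hbar=1$. Finally, $\mathsf h^p-\hbar^{2p-2}\mathsf h$ is central because $(\ad h)^p=\ad h$. It is $\theta$-invariant of degree $2p$, and it lifts $t^p$. So it equals $s(t)$ by \eqref{kernel}. \qed

\subsection{The Brauer Group}
For related uses of a contracting action to control Brauer classes, see \cite{KT}.

\begin{lemma}\label{brauer}
The automorphism $\sigma$ acts trivially on the $p$-primary torsion of $\Br(\wh\fX)$.
\end{lemma}
\begin{proof}
It suffices to treat the $p$-torsion. Indeed, $\sigma$ is then unipotent on each $\Br(\wh\fX)[p^l]$, and its order is prime to $p$. The $p$-torsion is a quotient of $H^1_{\text{\'et}}(\wh\fX,\cO^\times/p)$. On the regular scheme $\wh\fX$ there is an exact sequence of \'etale sheaves (see \cite{Sh})
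\[
0\to\cO^\times/p\xrightarrow{\ d\log\ }\Omega^1_{\mathrm{cl}}\xrightarrow{\ \iota-\mathsf C\ }\Omega^1\to0,
\]
where $\iota$ is the inclusion of closed forms. The cohomology groups of the last two sheaves are the products of the graded pieces of the corresponding groups on $\fX$. The map $\iota$ preserves degrees, while $\mathsf C$ divides them by $p$.

The kernel of $\mathsf C$ is $\Fr_*\cO/\cO$, which has no higher cohomology. So $\mathsf C$ is surjective on $H^0$ and injective on $H^1$.

We check that $\iota-\mathsf C$ is surjective on $H^0$. There are no forms of negative degree, by Lemma \ref{degrees}. In degree $0$ the spaces are finite-dimensional, $\iota$ is injective and $\mathsf C$ is surjective. So both maps are bijective there, and Lang's theorem applies. Given $\alpha_0$ homogeneous of positive degree, choose homogeneous closed forms $\alpha_l$ with $\mathsf C\alpha_l=\alpha_{l-1}$ for $l\ge1$. The series $-\sum_{l\ge1}\alpha_l$ converges, and it maps to $\alpha_0$.

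Thus $H^1(\cO^\times/p)$ is the kernel of $\iota-\mathsf C$ on $H^1(\Omega^1_{\mathrm{cl}})$. Let $(\eta_j)$ be an element of this kernel, so that $\iota\eta_j=\mathsf C\eta_{pj}$ for all $j$. Injectivity of $\mathsf C$ gives $\eta_j=0$ for $p\nmid j$. By induction it gives $\eta_j=0$ for all $j\ne0$. So the kernel lies in degree $0$, where $\sigma$ acts trivially.
\end{proof}

\end{document}
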